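\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\eps{\epsilon}
\def\one{{\mathbf 1}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Planar tiles with and without FLC]{Translational tiles of the plane, with and without finite local complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study tilings of the plane by translates of one bounded measurable set.
If such a set tiles at all, we prove that it has a tiling which is a finite
union of translated lattices with a common nonzero period. It has a doubly
periodic tiling if and only if it has a tiling with finite local complexity,
and this is always so when it is connected and is the closure of its interior.
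Along the way we show that, for any finite set of bounded measurable
prototiles, finite local complexity can fail only through sliding along
parallel lines.
\end{abstract}

\maketitle

\section{Introduction}

A tiling has {\em finite local complexity} (FLC) when nearby tiles have only
finitely many relative positions. Without this property tiles may slide along
fault lines, and the tiling can no longer be described by a finite alphabet.
This is one reason why much less is known about tilings of $\R^2$ by a single
shape than about tilings of $\Z^2$. Another is that, even with FLC, the
positions of the tiles may generate a dense group.

In this paper we deal with both difficulties for an arbitrary bounded
measurable tile, moved by translations only. We show that such a tile can never
force its tilings to have no period, and that fault lines are the only possible
obstruction to a tiling with two independent periods.

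\subsection{Past work}

Kenyon \cite{Kenyon} proved that, for finitely many topological disks in the
plane, infinite local complexity under translations comes from sliding along
straight edges. Frank and Sadun \cite{FS} studied the compact tiling spaces
that result, and found that fault lines raise their dimension and show up in
their cohomology. We use their topology throughout.

The periodic tiling conjecture asks whether a set that tiles $\R^d$ by
translations has a tiling with $d$ independent periods; see \cite{Greenfeld}
for a survey. Lagarias and Wang \cite{LW} proved it for $d=1$. Greenfeld and
Tao \cite{GT2} disproved it for large $d$, and the preprint \cite{OpenAI} gives
a counterexample for $d=3$. Its analogue for $\Z^2$ is a theorem of
Bhattacharya \cite{Bh}, refined in \cite{GT1,GT3}.

In $\R^2$ the positive results have required special shapes. Doubly periodic
tilings exist for topological disks \cite{BN,Kenyon}, and de Dios Pont,
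Greb\'{\i}k, Greenfeld and Madrid \cite{DGGM1} obtained them for polygonal sets
with rational vertices. For polygonal sets with edges parallel to the axes, the
same authors \cite{DGGM2} recently obtained a tiling that is a finite union of
translated lattices, and FLC already figures in their discussion. An example of
a tiling made from two incommensurate lattices is given in \cite{Bolzano}.

We borrow several ideas. Splitting a tiling into simpler tilings is modeled on
the one-dimensional theory of Kolountzakis and Lagarias \cite{KL}.
Lemma~\ref{frob} is the argument of Kari and Szabados \cite{KS}, a descendant
of Tijdeman's dilation lemma \cite{Tij}; annihilators of Delone sets are
studied in \cite{HK}. Reducing a periodic decomposition modulo 1 to get
polynomials, and passing from singly periodic pieces to a doubly periodic
tiling, come from \cite{Bh,GT1}. A $\Q$-linear retraction of $\R$ onto $\Q$ is
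used, for a different purpose, in \cite{GT3}.

\subsection{Tilings, limits and faults}

A {\em prototile} is a bounded measurable subset of $\R^2$ of positive area.
Regions and functions of a continuous variable are identified when they agree
almost everywhere. Given finitely many prototiles, a {\em tiling} of a region
$R$ is a family of their translates whose indicator functions add up to
$\one_R$. When no region is named, $R=\R^2$. For a single prototile $\Omega$ we
identify a tiling with its set $A$ of translation vectors. A tiling has FLC if,
for each $\rho$, only finitely many differences of its translation vectors are
shorter than $\rho$.

Copies of a prototile that are too close together overlap, so a unit ball
contains a bounded number of translation vectors. We write $T_n\to T$ if each
tile $t$ of $T$ has a translate $t+\eps_n(t)$ in $T_n$, where the
{\em displacement} $\eps_n(t)$ tends to $0$, and if on each bounded region
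these translates account for all of $T_n$ when $n$ is large. This is the third
topology of \cite{FS}. The space of tilings is compact, by a diagonal argument
and the continuity of translation in $L^1$.

A {\em fault} in a tiling of the plane is a nonempty proper subfamily whose
union is invariant under all translations in some direction. Sliding this
subfamily by any amount in that direction gives another tiling. For
disconnected tiles the two sides of a fault may be interleaved sets of lines
rather than half-planes.

\subsection{Outline of paper}

In section \ref{algebra} we show that a local linear relation among translates
splits into relations with finitely many offsets. We deduce that every tiling
by one tile satisfies a difference equation. In section \ref{faults} we extend
Kenyon's theorem to measurable prototiles (Theorem \ref{kenyon}).

Section \ref{flc} treats tilings with FLC, and section \ref{general} reduces
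the general case to that one. For a prototile $\Omega$ that tiles the plane,
the results are as follows.
\begin{itemize}
\item $\Omega$ has a tiling that is a finite union of translated lattices, all
sharing a nonzero period (Theorem \ref{main}).
\item $\Omega$ has a doubly periodic tiling if and only if it has a tiling with
FLC (Theorem \ref{flcthm}). In particular it has one if none of its tilings has
a fault.
\item $\Omega$ has a doubly periodic tiling if it is connected and is the
closure of its interior (Corollary \ref{connected}).
\end{itemize}
It follows that one can decide whether a polygonal set with algebraic vertices
tiles the plane (Corollary \ref{decide}). We do not claim that the lattices in
the first statement can always be made commensurate. Section \ref{open} lists
some remaining questions.

\section{The algebra of a tiling equation}
\label{algebra}

In this section the dimension $d$ is arbitrary. A {\em weight} is a numerical
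function $\psi$ on $\R^d$, considered at every point and not merely almost
everywhere. It has {\em bounded density} if the sums of $|\psi|$ over unit
balls are bounded. We write
$$(\psi*g)(x)=\sum_a\psi(a)g(x-a),$$
so that $A$ tiles $R$ when $\one_A*\one_\Omega=\one_R$. The finitely supported
integer weights form the group ring $\Z[\R^d]$, which is an integral domain. We
say that $c$ {\em kills} $g$ if $c*g=0$. Put $\nabla_v=\delta_v-\delta_0$. A
{\em difference product} is a product of factors $\nabla_v$ with $v\ne0$. Since
bounded polynomials are constant, a bounded function killed by a power of
$\nabla_v$ is killed by $\nabla_v$.

\begin{lem}\label{basic}
{\rm(a)} Let $g\neq0$ have bounded support and take values in a $\Q$-vector
space. No nonzero $c\in\Z[\R^d]$ kills $g$. If $d=1$ and $g$ is complex valued,
neither does any nonzero weight $c$ whose support is locally finite and bounded
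on one side.

{\rm(b)} A bounded weight $\phi$ killed by
$\nabla_{\gamma_1}*\cdots*\nabla_{\gamma_m}$ is a sum of bounded
$\gamma_j$-periodic weights $\phi_j$, supported in
$\supp\phi+\sum\Z\gamma_i$.

{\rm(c)} If also $\phi$ has bounded density and the $\gamma_j$ are parallel,
then we can arrange that the periods are pairwise incommensurate, that the
$\phi_j$ have bounded density, and that
$\phi_j(x)=\lim_{k\to\infty}\phi(x+k\gamma_j)$.
\end{lem}

\begin{proof}
(a) Take a linear functional $l$ with a unique minimum on $\supp c$, at $v$.
Let $t$ be maximal such that $g=0$ almost everywhere on $\{l<t\}$. For small
$\eta>0$ we have $c*g=c(v)\delta_v*g$ on $\{l<t+l(v)+\eta\}$, and this is not
zero. Measurability of $g$ is not needed.

(b) Let $\phi_1(x)$ be the value of a fixed invariant mean on the sequence
$\phi(x+k\gamma_1)$. The product $D$ of the other factors makes $D*\phi$
periodic under $\gamma_1$, so $D*\phi_1=D*\phi$. Continue with $\phi-\phi_1$.

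(c) Taking means preserves bounded density. Combine summands whose periods are
commensurate. For $i\ne j$ the points $x+k\gamma_j$ are then distinct modulo
$\Z\gamma_i$, so $\phi_i(x+k\gamma_j)\to0$ by summability.
\end{proof}

\begin{lem}\label{frob}
Let $\phi$ be a bounded integer-valued weight or function that is killed by a
nonzero $c\in\Z[\R^d]$. Let $q=n!$, where $n\ge\|c\|_1\|\phi\|_\infty$. Then
$\phi$ is killed by $\prod\nabla_{q(v-v')}$, the product being over the pairs
of distinct points $v,v'$ of $\supp c$.
\end{lem}

\begin{proof}
Put $c^{(r)}=\sum c(v)\delta_{rv}$. For a prime $p$ we have
$c^{(p)}\equiv c^{*p}\pmod p$, so $p$ divides the values of $c^{(p)}*\phi$. If
$p>n$ these values must vanish. By repetition, $c^{(r)}$ kills $\phi$ for every
positive $r$ prime to $q$. Taking $r=1+kq$ gives
$$\sum_v\delta_{qv}^{*k}*\bigl(c(v)\delta_v*\phi\bigr)=0,\qquad k=0,1,\dots,$$
so the Vandermonde determinant of the $\delta_{qv}$ kills $\phi$.
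\end{proof}

The next proposition is our substitute for FLC.

\begin{prop}\label{split}
Let $\mathcal G$ be a finite set of functions on $\R^d$ with values in a
$\Q$-vector space, and fix $\rho$ and $N$. There are a finite symmetric set
$F\subset\R^d$ and a constant $C$ such that, for each $\eta\in(0,1]$, some
nonzero $\Delta\in\Z[\R^d]$ with $\supp\Delta\subset B(0,\eta)$ and
$\|\Delta\|_1\le C$ has the following property.

Let $g_1,\dots,g_k\in\mathcal G$ and $a_1,\dots,a_k\in B(z,\rho)$, with
$k\le N$, and suppose that $\sum\delta_{a_i}*g_i$ is constant on $B(z,3)$. If
$a_i-a_j\notin F$ whenever $i\in I$ and $j\notin I$, then
$$\Delta*\sum_{i\in I}\delta_{a_i}*g_i=0\quad\hbox{on }B(z,1).$$
\end{prop}

\begin{proof}
Take $z=0$. Fix $g_1,\dots,g_k$ and a point $a^0$ of the compact set
$\overline{B(0,\rho)}^{\,k}$. Let $X$ be the set of $x\in(\R^d)^k$ for which
$\sum\delta_{a_i^0+x_i}*g_i$ is constant on $B(0,3)$. Over the field of
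fractions of $\Z[\R^d]$, consider the span of the vectors
$$e(x)=(\delta_{x_1},\dots,\delta_{x_k}),\qquad x\in X,\quad \max|x_i|<\eps.$$
For all small $\eps$ this is one fixed space $V$. Choose finitely many
equations $\sum c_i*y_i=0$ that define $V$, with $c_i\in\Z[\R^d]$. Shrink
$\eps$ until it is less than $1/2$, and less than half the distance between any
two distinct points in the supports of these coefficients.

Let $x\in X$ with $\max|x_i|<\eps$, and sort the indices into classes $J$ by
the value of $x_i$. In the equation $\sum c_i*\delta_{x_i}=0$, terms from
different classes have disjoint supports. Hence $\sum_{i\in J}c_i=0$, which
says that the vector $\one_J$ lies in $V$.

If such an $x$ exists, choose a basis $e(x^1),\dots,e(x^r)$ of $V$ with the
$x^l\in X$ as small as we please, and let $\Delta_0$ be a nonzero $r\times r$
minor. Then $\|\Delta_0\|_1\le N!$. Cramer's rule gives
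$\Delta_0\one_J=\sum b_l\,e(x^l)$ with $b_l\in\Z[\R^d]$, where $\Delta_0$ and
the $b_l$ are supported as near to $0$ as we please. Therefore
$\Delta_0*\sum_{i\in J}\delta_{a_i^0+x_i}*g_i$ is constant on $B(0,2)$.

For each choice of $g_1,\dots,g_k$, cover the compact set by finitely many of
these $\eps$-neighborhoods. Let $F$ consist of all the differences
$a_i^0-a_j^0$ at their centers. Then a set $I$ as in the statement is a union
of classes $J$. Take $\Delta$ to be the product of all the $\Delta_0$ and one
short difference $\nabla_v$.
\end{proof}

\begin{prop}\label{annih}
Let $g\ne0$ have bounded support and take values in a $\Q$-vector space. If
$\psi$ is an integer weight of bounded density and $\psi*g$ is constant, then a
difference product kills $\psi$.
\end{prop}

\begin{proof}
Choose an integer $\rho$ with $\supp g\subset B(0,\rho-3)$. Apply
Proposition~\ref{split} to the finitely many functions $\psi(a)g$, with
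$\eta=1$ and with $N$ bounding the number of points of $\supp\psi$ in a ball of
radius $\rho$. Let $\Gamma$ be the group generated by $F$ and $\Z^d$. Write
$Q_n=[-n,n)^d$, and choose an integer $n$ such that the {\em frame}
$Q_{n+2\rho}\setminus Q_n$ has less than half the volume of $Q_n$.

Restrict a translate of $\psi$ to $Q_{n+2\rho}$, and join two points of its
support when their difference is in $F$. Call the restriction to a connected
component a {\em piece}. Every piece $\xi$ satisfies $\Delta*\xi*g=0$ on
$Q_{n+\rho}$. So if a rational combination $\xi$ of pieces vanishes on the
frame, then $\Delta*\xi*g=0$ everywhere, and $\xi=0$ by Lemma \ref{basic}(a).

Pieces have boundedly many points, so the differences of points within a piece
project to a finite set $K\subset\Gamma/\Z^d$. This group is finitely generated
and abelian, so it has a finite nonempty subset $\Phi$ with
$|\Phi+K|\le2|\Phi|$. Let $U$ be the set of points of $\Gamma\cap Q_n$ that
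project into $\Phi$. A piece that meets $U$ is supported on points of $\Gamma$
that project into $\Phi+K$, and the frame contains fewer than
$(2n)^d|\Phi|=|U|$ such points. These pieces therefore span a space of
dimension less than $|U|$.

The restriction to $U$ of any translate of $\psi$ is a sum of restrictions of
these pieces. Thus some nonzero integer vector on $U$ is orthogonal to all
translates of $\psi$. Now apply Lemma \ref{frob}.
\end{proof}

\section{Analyzing a limit --- how faults arise}
\label{faults}

We begin on the line, where nothing can slide.

\begin{lem}\label{flux}
Let $S_1,\dots,S_k$ be sets of positive measure that partition an open
interval, and let $\eps_n(i)\to0$. Suppose that, on each compact subinterval,
the sets $S_i+\eps_n(i)$ also form a partition for large $n$. Then
$\eps_n(1)=\dots=\eps_n(k)$ for large $n$.
\end{lem}

\begin{proof}
We may assume $\eps_n(1)=0$. Suppose $e_n=\max_i|\eps_n(i)|>0$ along a
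subsequence. The function
$$\Phi_n(y)=\sum_i\int_{y-\eps_n(i)}^{y}\one_{S_i}$$
has derivative zero, so it is constant on any given compact subinterval for
large $n$. At a density point of $S_i$ it equals $\eps_n(i)+o(e_n)$. Hence
$\eps_n(i)=o(e_n)$ for every $i$, which is impossible.
\end{proof}

Now fix finitely many prototiles, and let $T_n\to T$ be tilings of the plane.
Pass to a subsequence along which any two tiles of $T$ have either equal
displacements for all large $n$, or different displacements for all large $n$.
This sorts the tiles into classes. The union of a class is a {\em plate}.

\begin{prop}\label{shear}
If there is more than one plate, then all plates are invariant under the
translations in one direction $u$. Along a subsequence, for any two tiles,
$\eps_n(t)-\eps_n(t')$ is parallel to $u$ for large $n$. The direction $u$
belongs to a finite set that depends only on the prototiles.
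\end{prop}

\begin{proof}
{\em Step 1. A differential equation.} Apply Proposition \ref{split} to the
indicator functions of the prototiles, with $\rho$ and $N$ large. Since $F$ is
finite, two tiles of $T_n$ in a given bounded region whose offset lies in $F$
have the same displacement once $n$ is large. So $\Delta*\one_G=0$ for every
plate $G$. By Lemma \ref{frob}, $\one_G$ is killed by a difference product with
boundedly many factors and with steps $O(\eta)$. Divide by the lengths of the
steps and let $\eta\to0$ along a subsequence. We get
$$\partial_{u_1}\cdots\partial_{u_p}\one_G=0$$
in the sense of distributions, where the $u_j$ depend only on the prototiles.
Averaging as in Lemma \ref{basic}(b), now with weak-$*$ limits in $L^\infty$,
we write $\one_G$ as a sum of bounded functions, one for each direction among
the $u_j$, and constant in that direction.

{\em Step 2. A jump.} Fix a plate $G$. Since $\one_G$ is not constant, one of
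the summands is not almost everywhere equal to a continuous function. Call its
direction $u$, and make it vertical. Then
\begin{equation}\label{ridge}
\one_G(x,y)=w(x)+h(x,y),\qquad h(x,y)=\sum_{j=1}^s w_j(y+a_jx),
\end{equation}
with distinct $a_j$, and $x\mapsto h(x,\cdot)$ is continuous into
$L^1_{\rm loc}$. At some $x_0$ the essential upper and lower limits
$\alpha>\alpha'$ of $w$ differ. Both $\alpha+h(x_0,\cdot)$ and
$\alpha'+h(x_0,\cdot)$ are limits of indicator functions, so the first is
identically 1. Thus there are points $x_k\to x_0$, which may be taken in any
set of full measure, with $\one_G(x_k,\cdot)\to1$ in $L^1_{\rm loc}$.

{\em Step 3. No horizontal motion.} Pass to a further subsequence so that the
horizontal displacements of any two plates are eventually equal or eventually
different. Suppose that those of $G$ and $G'$ differ, by $b_n\ne0$. Decompose
$\one_{G'}=w'+h'$ as in \eqref{ridge}, with summands $w'_j$ in $h'$. The
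displaced plates are disjoint on larger and larger regions. By Step 2,
$h'(x_0+b_n,\cdot)$ is therefore constant on intervals that exhaust $\R$.

If $\chi$ is a test function with integral zero, the smooth function
$x\mapsto\int h'(x,y)\chi(y)\,dy$ vanishes at $x_0+b_n$ for large $n$, so all
its derivatives vanish at $x_0$. With $v_j(y)=w'_j(y+a_jx_0)$, this says that
$\sum_j a_j^k v_j^{(k+1)}=0$ for all $k\ge0$. Differentiating further,
$$\sum_j a_j^kv_j^{(s)}=0,\qquad 0\le k<s.$$
So each $v_j$ is a bounded polynomial, hence constant, and $G'$ is a union of
vertical lines.

Then $G'$ has a vertical jump too, and it can play the role of $G$. Every plate
differs in horizontal displacement from $G$ or from $G'$, so every plate is a
union of vertical lines. Lemma \ref{flux}, applied to a horizontal interval
meeting $G$ and $G'$, now gives a contradiction.

{\em Step 4.} All plates thus have the same horizontal displacement, which we
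subtract. By Lemma \ref{flux}, for almost every vertical line, the tiles
meeting it in positive length lie in a single plate.
\end{proof}

\begin{thm}\label{kenyon}
If a tiling of the plane by finitely many prototiles does not have FLC, then
some limit of its translates has a fault. Only finitely many directions of
faults occur among all tilings by these prototiles.
\end{thm}

\begin{proof}
Take pairs of tiles with bounded and distinct offsets, move the first tile of
each pair to the origin, and pass to a limit. There are at least two plates,
and any one of them is a fault. For the second statement, slide a given fault
by $1/n$ and apply Proposition \ref{shear}.
\end{proof}

For example, suppose that the prototiles carry a substitution with linear
expansion $M$. Substitution turns a fault of direction $u$ into one of
direction $Mu$. So FLC is automatic if no power of $M$ has a real eigenvector.

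\section{The case of finite local complexity}
\label{flc}

From now on there is one prototile $\Omega$. In this section $R$ is a doubly
periodic region of positive area. We need such regions, and not just the plane,
in section \ref{general}. The first lemma is the usual pigeonhole argument.

\begin{lem}\label{pigeon}
If a tiling $A$ of $R$ has FLC and a period $\gamma\ne0$, then $R$ has a doubly
periodic tiling. If $\gamma\in\Z^2$ and $A$ lies in finitely many cosets of
$\Z^2$, both periods can be taken in $\Z^2$.
\end{lem}

\begin{proof}
Take $\gamma$ vertical and fix a large $W$. The vertical strips of width $2W$
centered at points of $A$ show finitely many patterns. Choose $a,a'\in A$ with
the same pattern and with $a'$ more than $W$ to the right of $a$. Under the
second hypothesis, choose them in the same coset. For $v=a'-a$, the doubly
periodic function $\nabla_v*\one_R$ vanishes on a wide strip, hence everywhere.
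Now repeat with period $v$ the part of $A$ in the half-open vertical strip from
$a$ to $a'$.
\end{proof}

\begin{thm}\label{flcthm}
If $\Omega$ has a tiling of $R$ with FLC, then it has a doubly periodic tiling
of $R$.
\end{thm}

\begin{proof}
{\em Step 1. Finding a lattice.} Passing to a minimal subset of the orbit
closure, and translating, we may assume that the tiling $A$ is repetitive:
every patch recurs with bounded gaps. Proposition \ref{annih} applies to
$\nabla_v*\one_A$, where $v$ is a period of $R$. So some product
$\nabla_{\gamma_1}*\cdots*\nabla_{\gamma_m}$ kills $\one_A$. Take $m$ minimal.
By Lemma \ref{pigeon} we may assume $m\ge2$. Put
$$D_j=\prod_{i\ne j}\nabla_{\gamma_i},\qquad \psi_j=D_j*\one_A .$$
Each $\psi_j$ is nonzero and $\gamma_j$-periodic. Its support is relatively
dense, by repetitivity, and lies in a finite union of translates of $A$.

No two of the $\gamma_j$ are parallel. Commensurate ones could be replaced by a
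single common multiple, contradicting minimality. Incommensurate ones would
give parallel progressions in the supports with infinitely many bounded
differences, contradicting FLC.

Let $\Lambda=\Z\gamma_1+\Z\gamma_2$, and fix a progression $p+\Z\gamma_1$ in
$\supp\psi_1$. Every $\gamma_2$-progression in $\supp\psi_2$ passes within a
bounded distance of it. By FLC, $\supp\psi_2$ lies in finitely many cosets of
$\Lambda$, and by FLC and relative density so does $A$. In particular every
$\gamma_j$ is in $\Q\Lambda$.

The sequence $(\one_R(x+\lambda))_{\lambda\in\Lambda}$ depends on $x$ only
through the intersection of $x-\Omega$ with these cosets. So there are finitely
many such sequences for $x$ in a bounded set, and hence, since $R$ is doubly
periodic, for almost all $x$. Those that occur with positive measure are
permuted by $\Lambda$. Thus a subgroup of finite index in $\Lambda$ preserves
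$R$.

Choose coordinates with $\Q\Lambda=\Q^2$, and a $\Q$-linear map
$\theta:\R\to\Q$ with $\theta(1)=1$. Then $\R^2=(\ker\theta)^2\oplus\Q^2$.
After rescaling by an integer,
$$A\subset T+\Z^2,\qquad T\subset(\ker\theta)^2\hbox{ finite}.$$
Replacing the $\gamma_j$ by multiples, we may assume that they lie in $\Z^2$
and preserve $R$. By Lemma \ref{basic}(b),
\begin{equation}\label{decomp}
\one_A=\phi_1+\dots+\phi_m,
\end{equation}
where $\phi_j$ is bounded, $\gamma_j$-periodic and supported in $T+\Z^2$.

{\em Step 2. Lines can be exchanged.} Call a weight on a line {\em null} if it
kills $\one_\Omega$. We claim that for some $q\geq1$, for all $j$ and all
$v\in q\Z^2$, the restriction of $\nabla_v*\phi_j$ to every line parallel to
$\gamma_j$ is null.

Fix $j$, and use $GL_2(\Z)$ to make $\gamma_j=(0,h)$. Let $\xi$ be a
$\gamma_j$-periodic weight on $T+\Z^2$ that kills $\one_\Omega$ and vanishes on
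a vertical strip wider than $\Omega$. Then its parts to the left and right of
the strip kill $\one_\Omega$ separately. For either part, vertical Fourier
coefficients give
$$\sum_s\hat\xi(s,k)\,g_k(x-s)=0,\qquad
g_k(x)=\int\one_\Omega(x,y)e^{-2\pi iky/h}\,dy .$$
By Lemma \ref{basic}(a), for each $k$ either $g_k=0$ or all $\hat\xi(s,k)$
vanish. Hence every column of $\xi$ is null.

The weight $D_j*\phi_j=D_j*\one_A$ kills $\one_\Omega$ and takes finitely many
values. By the pigeonhole principle, the last paragraph applies to
$\xi=\nabla_{(N,0)}*D_j*\phi_j$ for some $N\ge1$. Choose a multiple $N'$ of $N$
with $(N',0)\in\Z\gamma_i+\Z\gamma_j$ for all $i\ne j$. On $\gamma_j$-periodic
weights, each $\nabla_{\gamma_i}$ with $i\ne j$ divides $\nabla_{(N',0)}$. So
$\nabla_{(N',0)}^{*m}*\phi_j$ has null columns. Along a progression of step
$N'$, the columns of $\phi_j$ modulo null columns thus form a bounded
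polynomial sequence in a finite-dimensional space. They are constant, and the
claim follows.

We take $q$ so divisible that $q\Z^2$ preserves $R$ and, for each $j$, lies in
the lattice $\Z(N',0)+\Z\gamma_j$ just found. The weight
$\nabla_{(N',0)}^{*m}*\phi_j$ is also integer valued. So, on each coset of
$q\Z^2$, Newton interpolation gives a real polynomial $P$ with
\begin{equation}\label{poly}
\phi_j(t+x)\equiv P(l_j(x))\pmod 1,\qquad t\in T,\ x\in\Z^2,
\end{equation}
where $l_j$ is a nonzero integer linear form vanishing on $\gamma_j$.

{\em Step 3. Removing irrational coefficients.} Irrational coefficients in
\eqref{poly} allow indicator functions such as
$\{\alpha x\}+\{\alpha y\}-\{\alpha(x+y)\}$, and we want to be rid of these.
For $r\equiv1\pmod q$ define
$$\phi^{[r]}(t+x)=\phi(t+rx),\qquad t\in T,\ x\in\Z^2 .$$
Suppose $t+x$ and $t_0+x_0$ lie on one line parallel to $\gamma_j$. Applying
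$\theta$ to the equation $l_j(t-t_0)+l_j(x-x_0)=0$ gives $l_j(x-x_0)=0$. Hence
$(r-1)(x-x_0)\in\Z\gamma_j$, and
$$\phi_j^{[r]}(t+x)=\phi_j\bigl(t+x+(r-1)x_0\bigr).$$
On this line, $\phi_j^{[r]}$ is therefore a translate of $\phi_j$ by a single
vector of $q\Z^2$. By Step 2,
$\phi_j^{[r]}*\one_\Omega=\phi_j*\one_\Omega$. So $\one_A^{[r]}$ is again the
indicator function of a tiling of $R$.

Choose $\beta_1,\dots,\beta_s$, rationally independent together with 1, such
that all coefficients in \eqref{poly} lie in $\Q+\sum\Z\beta_i$. By Weyl's
equidistribution theorem for polynomials, there are $r_n\equiv1\pmod q$ with
$\beta_ir_n^k\to0\pmod1$ for all $i$ and all degrees $k\ge1$ that occur. Pass
to a subsequence on which $r_n$ is constant modulo the remaining denominators
and the $\phi_j^{[r_n]}$ converge pointwise. The limit is a tiling of $R$ with
a decomposition \eqref{decomp} in which every $\phi_j$ is doubly periodic
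modulo 1.

The $\phi_j$ now take finitely many values. Passing to a minimal subset of the
orbit closure under $q\Z^2$, we may also assume that $(\phi_1,\dots,\phi_m)$ is
uniformly recurrent. It is then uniformly recurrent under every sublattice as
well.

{\em Step 4. Separating the directions.} Fix $j$, and again make $\gamma_j$
vertical. Choose $b$, and then $a$, so that $(0,b)\in\Z\gamma_j$, so that
$\phi_j$ is constant modulo 1 on the cosets of $\Lambda_j=\Z(a,0)+\Z(0,b)$, and
so that $(a,0)\in\Z(0,b)+\Z\gamma_i$ for all $i\ne j$.

Consider one coset of $\Lambda_j$, and apply an invariant mean along its
columns. For $i\ne j$ the mean of $\phi_i$ is the same in every column. So the
density of $A$ in a column is $\phi_j+c$, where $c$ is a constant. These
densities lie in $[0,1]$ and differ by integers. If $\phi_j$ is not constant on
the coset, they all equal 0 or 1. The set where $\one_A\ne\phi_j+c$ then has
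density zero in every column, and it is empty by uniform recurrence.

Hence, on each coset of $\bigcap\Lambda_j$, either all the $\phi_j$ are
constant or $\one_A=\phi_j+c$ for some $j$. We obtain a partition
$A=A_1\sqcup\dots\sqcup A_m$, with $A_j$ invariant under a nonzero multiple
$\gamma_j'$ of $\gamma_j$.

{\em Step 5. Conclusion.} Let $R_j$ be the region tiled by $A_j$. Its indicator
function is killed by $\nabla_{\gamma_j'}$ and, since
$\sum\one_{R_i}=\one_R$, by $\prod_{i\ne j}\nabla_{\gamma_i'}$. It is therefore
killed by a power of some $\nabla_v$ with $v$ transverse to $\gamma_j$, so
$R_j$ is doubly periodic. Apply Lemma \ref{pigeon} to each nonempty $A_j$. All
the resulting periods are in $\Z^2$, so the union is doubly periodic.
\end{proof}

\section{General tiles}
\label{general}

By Theorems \ref{kenyon} and \ref{flcthm}, it remains to study a tile $\Omega$
that has a tiling with a fault. We take the fault to be vertical.

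Let $\omega(x)$ be the length of the vertical section of $\Omega$ at $x$, and
let $S=\{\omega>0\}$. For a tiling $A$, let $H(A)$ be the set of first
coordinates of its points. In a locally finite set $H\subset\R$, join $s$ to
$s'$ if $s+S$ and $s'+S$ overlap in positive measure. {\em Components} will
mean components of this graph. If $H(A)\subset H$, then the sets $K+S$
partition $\R$ as $K$ runs over the components of $H$, and
$A_K=A\cap(K\times\R)$ tiles $(K+S)\times\R$. If $H$ has period $L$, an
infinite component contains two points congruent modulo $L$, so it is invariant
under a multiple of $L$. Consequently there are only finitely many infinite
components.

Call a tiling $A$ {\em admissible} if it has a vertical fault and $H(A)$ is
locally finite, periodic, and the support of a weight $\nu\ge0$ with
$\nu*\omega=1$.

\begin{lem}\label{columns}
If $A$ has a vertical fault, there is an admissible tiling $A'$ with
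$H(A')\subset H(A)$.
\end{lem}

\begin{proof}
Let the fault $P\subset A$ tile $E\times\R$. Every limit of vertical translates
of $A$ has a fault that tiles the same region.

{\em Step 1. $H(A)$ is locally finite.} Otherwise there are $a_n\in A$ whose
first coordinates are distinct and converge. Translate $A$ vertically to put
$a_n$ on the horizontal axis, and pass to a subsequence along which the
translates of $A$ and of $P$ converge. Slide the $n$-th translate of $P$ by an
amount tending to 0, chosen so that no tile inside the fault has the same
displacement as a tile outside it. Every plate then lies in $E\times\R$ or in
its complement, so the direction in Proposition \ref{shear} is vertical.

All tiles therefore have the same horizontal displacement $b_n$, and $b_n\ne0$
for large $n$. For a bounded interval $J$, look at the finitely many tiles
covering $J\times[0,1]$. Each stays on its side of the fault, so
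$\one_E(x+b_n)=\one_E(x)$ on $J$ for large $n$. Thus $\one_E$ has derivative
zero, a contradiction.

{\em Step 2. The column densities satisfy a difference equation.} Replace $A$
by a member of a minimal set in the closure of its vertical translates. Then
$A$ has bounded gaps on every vertical line that it meets. Along a suitable
sequence $Y\to\infty$, the limits
$$\nu(s)=\lim\frac1Y\,\#\bigl(A\cap(\{s\}\times[0,Y))\bigr)$$
all exist. The weight $\nu$ has bounded density and support $H(A)$. Averaging
the tiling equation gives $\nu*\omega=1$.

By Proposition \ref{annih}, $D'*D*\one_A=0$, where $D'$ is a product of
vertical differences and $D$ is a product of nonvertical ones. We may assume
that neither product is empty. Lemma \ref{basic}(c) gives
$D*\one_A=\sum\psi_i$, where the $\psi_i$ are integer weights of bounded
density with pairwise incommensurate periods $(0,h_i)$. The functions
$\psi_i*\one_\Omega$ have these periods and add up to zero. So each is an
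integer-valued function $w_i(x)$ of $x$ alone. Put
$n_i(s)=\sum_{0\le y<h_i}\psi_i(s,y)$, and let $\bar D$ be the difference
product on $\R$ obtained by projecting $D$. Then
$$n_i*\omega=h_iw_i,\qquad \sum_i w_i=0,\qquad \bar D*\nu=\sum_i n_i/h_i .$$

The first equation says that $n_i$ kills the reduction of $\omega$ in the
$\Q$-vector space $\R/\Q h_i$. This reduction can be zero for at most one $i$,
say $i=1$. By Proposition \ref{annih} with $d=1$, some difference product $D''$
kills all the other $n_i$. By the first two equations $D''*n_1$ kills $\omega$,
and Proposition \ref{annih} applies to it as well. By the third equation, a
difference product kills $\nu$.

{\em Step 3. There is only one period.} By Lemma \ref{basic}(c),
$\nu=\sum\nu_i$ with nonzero $\nu_i\ge0$ of pairwise incommensurate periods
$L_i$. Each $\nu_i*\omega$ must be a constant $c_i>0$. Suppose there are at
least two summands.

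If $\supp\nu_i$ has a finite component $K$, then
$c_i\one_{K+S}=(\nu_i|_K)*\omega$. So $\nu_j*\one_{K+S}$ is a positive constant
for every $j$. Thus 1 is a real linear combination of finitely many of the
integer-valued functions $\one_{s+L_j\Z}*\one_{K+S}$, and hence also a rational
combination of them. Integrating over a period shows that $L_j$ is a rational
multiple of the length of $K+S$. This cannot hold for two values of $j$.

Otherwise each $\supp\nu_i$ has finitely many components $K$, all invariant
under a multiple of $L_i$. For each $i$ the sets $K+S$ partition $\R$, and each
lies in $E$ or in its complement. So $E$ has two incommensurate periods, which
is impossible. Hence $\nu$ is periodic, and so is its support.
\end{proof}

\begin{lem}\label{pieces}
If some tiling has a vertical fault, there is an admissible tiling $A$ such
that $A_K$ has FLC for every component $K$ of $H(A)$.
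\end{lem}

\begin{proof}
For a locally finite $H$, let $V(H)$ be the space of weights $\nu$ on $H$ with
$\nu*\omega$ constant. It is finite dimensional, because by
Lemma \ref{basic}(a) a weight that kills $\omega$ and vanishes on a long
interval is zero. Choose an admissible $A$ for which $H=H(A)$ minimizes
$\dim V(H)$. Let $L$ be a period of $H$ and of all its infinite components.

Let $A'$ be a limit of translates of $A$ by $L\Z\times\R$. Then
$H(A')\subset H$, and $A'$ has a vertical fault because $H$ has more than one
component. Lemma \ref{columns} gives an admissible $A''$ with
$H(A'')\subset H(A')$. By minimality $V(H(A''))=V(H)$, and this space contains
a weight whose support is all of $H$. Hence $H(A')=H$.

Suppose that $a_n,b_n\in A_K$ have bounded and distinct differences. Translate
by $L\Z\times\R$, vertically if $K$ is finite, so that the $a_n$ stay bounded,
and pass to a limit $A'$. The horizontal displacements are eventually zero. By
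Lemma \ref{flux}, applied to a vertical line, tiles of $A'$ over adjacent
points of $K$ have equal displacements for large $n$. The same is true of tiles
over the same point. Every point of $K$ carries a tile of $A'$, so all tiles
over $K$ have equal displacements. Thus $a_n-b_n$ is eventually constant, a
contradiction.
\end{proof}

\begin{thm}\label{main}
Let $\Omega\subset\R^2$ be a bounded measurable set of positive area that tiles
the plane by translations. After a linear change of coordinates, there are a
partition of $\R$ into $\Z$-periodic measurable sets $E_1,\dots,E_r$, real
numbers $\beta_k$, and finite sets $T_k\subset\R^2$, such that
$$A_k=T_k+\Z(1,\beta_k)+\Z(0,1)$$
is a tiling of $E_k\times\R$ by $\Omega$. In particular
$A_1\cup\dots\cup A_r$ is a tiling of the plane with period $(0,1)$.
\end{thm}

\begin{proof}
If some tiling has FLC, Theorem \ref{flcthm} gives the result with $r=1$.
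Otherwise some tiling has a fault, by Theorem \ref{kenyon}. Take $A$ as in
Lemma \ref{pieces}, and let $L$ be a period of $H(A)$ and of its infinite
components. The components fall into finitely many orbits under $L\Z$. For a
representative $K$ of the $k$-th orbit, put $E_k=K+S+L\Z$. If $K$ is infinite,
$A_K$ tiles $E_k\times\R$ with FLC. If $K$ is finite, so does $A_K+\Z(L,0)$. By
Theorem \ref{flcthm}, each $E_k\times\R$ has a doubly periodic tiling $A_k$.

We may assume $r\ge2$. The periods of $E_k$ then form a discrete group
containing $L$, and the period lattice of $A_k$ projects into this group. So
$A_k$ has periods $(0,h_k)$ and $(L',\beta_k)$, where $L'$ is a multiple of $L$
that can be chosen independent of $k$. Let $n_k(s)$ count the points of $A_k$
in $\{s\}\times[0,h_k)$. Then $n_k*\omega=h_k\one_{E_k}$. Convolving on the
circle $\R/L'\Z$ gives
$$h_1\,(n_k*\one_{E_1})=h_k\,(n_1*\one_{E_k}).$$
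Both convolutions are nonzero and integer valued, so $h_k/h_1$ is rational. The
$A_k$ therefore share a vertical period. Rescale the two axes.
\end{proof}

\begin{cor}\label{connected}
Suppose that $\Omega$ tiles the plane, that its closure is connected, and that
its interior is dense in it. Then $\Omega$ has a doubly periodic tiling.
\end{cor}

\begin{proof}
By Theorems \ref{kenyon} and \ref{flcthm} we may take $A$ as in
Lemma \ref{pieces}. The closure of $S$ is an interval $J$, and $S$ contains a
dense open subset of $J$. So $s$ and $s'$ are joined exactly when
$|s-s'|<|J|$. Since $H(A)$ is periodic and has more than one component, all its
components $K$ are finite. The intervals $K+J$ have disjoint interiors, so
$K+S=K+J$ almost everywhere. Thus $A_K$ tiles a strip with FLC. Horizontal
translates of it tile the plane with FLC, and Theorem \ref{flcthm} applies.
\end{proof}

\begin{cor}\label{decide}
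There is an algorithm that decides whether a finite union $\Omega$ of triangles
with real algebraic vertices tiles the plane by translations.
\end{cor}

\begin{proof}
For $N=1,2,\dots$ test two statements. The first is that no packing by
translates of $\Omega$ covers $B(0,N)$. The second is that the conclusion of
Theorem \ref{main} holds with $\beta_k\in[0,1]$ and $T_k\subset[0,1]^2$, and
with $r$, the $|T_k|$, and the entries of the coordinate change and its inverse
all bounded by $N$. For this it suffices to check on $[0,1]^2$ that the
functions $\one_{A_k}*\one_\Omega$ are independent of $y$ and add up to 1.

Each statement involves a computably bounded number of triangles, and a
polygonal set is null exactly when its interior is empty. So both are
first-order statements about the real field, and are decidable by Tarski's
theorem \cite{Tarski}. If $\Omega$ does not tile, the first holds for some $N$
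by compactness. If it does tile, the second holds for some $N$.
\end{proof}

\section{Open problems}
\label{open}

\begin{enumerate}
\item Theorem \ref{main} produces one well-behaved tiling. Is {\em every}
tiling by a bounded measurable set a finite union of singly periodic sets? This
is true in $\Z^2$ \cite{GT1} and for rational polygonal sets \cite{DGGM1}.

\item Proposition \ref{split} holds in every dimension, but the proof of
Proposition \ref{shear} is planar. If a tiling of $\R^3$ by finitely many
measurable prototiles lacks FLC, must some limit of its translates contain a
nonempty proper subfamily whose union is invariant along a line?

\item Our arguments use compactness and give no estimates. For a polygonal set,
how large must $r$ and the $|T_k|$ be in terms of its geometry?

\item Boundedness of the tile enters already in Lemma \ref{basic}. What remains
of Theorem \ref{main} for unbounded tiles of finite area?
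\end{enumerate}

\end{document}
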